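\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\bbR{{\mathbb R}}
\def\bbZ{{\mathbb Z}}
\def\cE{{\mathcal E}}
\def\cK{{\mathcal K}}
\def\cT{{\mathcal T}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Interior point problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{28A75, 28A78, 42B25}
\keywords{orthogonal projection, pinned distance set, nonempty interior, dimension}

\begin{abstract}
How large must a compact subset of $\bbR^n$ be if almost all of its projections onto $m$-planes are to have interior points? We show that the critical dimension is $m+1$, improving the known sufficient value $2m$, and we find the sharp bound for the dimension of the exceptional set. (For $m\ge 3$ the sharp upper bound uses the recently announced local smoothing theorem.) We also construct a set of dimension $(d+1)/2$ in $\bbR^d$ whose distance sets, pinned at any of its points, are nowhere dense.
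\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

In 1954 Marstrand \cite{Mar} showed that a compact planar set of dimension greater than one projects onto a set of positive length in almost every direction. Mattila \cite{M1} extended this to the orthogonal projections $P_V$ of $\bbR^n$ onto subspaces $V\in G(n,m)$, $1\le m<n$: if $\dim (K)>m$, then $P_VK$ has positive $m$-dimensional measure for almost every $V$. (Here $\dim$ is Hausdorff dimension. We write $|\cdot|$ for Lebesgue measure and $\#$ for cardinality.) When does $P_VK$ contain an open subset of $V$? The best general result we know, due to Falconer and O'Neil \cite{FO} and to Peres and Schlag \cite{PS}, is that this happens for almost every $V$ if
\begin{equation}\label{2m}
\dim (K)>2m .
\end{equation}

A classical example limits any improvement. Let $B\subset\bbR^{m+1}\subset\bbR^n$ contain a line in every direction of $\bbR^{m+1}$ and have $(m+1)$-dimensional measure zero. Let $K$ be a compact set of positive measure in $\bbR^{m+1}\setminus(B+{\mathbb Q}^{m+1})$. In each direction a dense family of lines misses $K$, and so
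\begin{equation}\label{example}
\text{$\dim (K)=m+1$ and every $P_VK$ has empty interior.}
\end{equation}
Thus \eqref{2m} is sharp for $m=1$. Whether it is sharp for $m\ge2$ has been an open question; see \cite{M3} and the survey \cite{M4}.

The count behind Theorem \ref{startheorem} below is adapted from the work of D. Oberlin and R. Oberlin \cite{OO} on unit distances in fractal sets. They single out one level set of the distance function, thicken it, and treat the result as an incidence problem. Their upper bounds come from dyadic $L^2$ estimates and from a count of stars, in which affinely independent leaves nearly determine the center. Their lower bounds come from products whose factors have different scales. Interior point problems also concern individual level sets, since $P_VK$ omits a point exactly when one plane misses $K$. Write
\begin{equation*}
\cE_m(K)=\{V\in G(n,m): P_VK\text{ has empty interior in }V\}
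\end{equation*}
and recall that $G(n,m)$ has dimension $m(n-m)$. Counting stars already improves \eqref{2m} substantially:

\begin{theorem}\label{startheorem}
Fix $k\ge1$. If $K\subset\bbR^n$ is compact and $\dim (K)>m+k+\frac{m}{k+1}$, then
\begin{equation*}
\dim\big(\cE_m(K)\big)\le m(n-m)+m+k+\frac{m}{k+1}-\dim (K).
\end{equation*}
In particular, $P_VK$ has nonempty interior for almost every $V$.
\end{theorem}
\noindent The choice $k=1$ improves \eqref{2m} for every $m\ge3$, and $k=\lfloor\sqrt m\rfloor$ replaces $2m$ by $m+2\sqrt m$. (All proofs are in \S\ref{proofs}.)

Our main goal is to evaluate
\begin{equation*}
e_{n,m}(s)=\sup\big\{\dim\big(\cE_m(K)\big):K\subset\bbR^n\text{ compact},\ \dim (K)\ge s\big\}.
\end{equation*}
By \eqref{example} we have $e_{n,m}(s)=m(n-m)$ for $s\le m+1$. Peres and Schlag \cite{PS} proved that
\begin{equation}\label{PSbound}
e_{n,m}(s)\le m(n-m)+2m-s\qquad\text{if } s>2m .
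\end{equation}
As far as we know, the sharpness of \eqref{PSbound} has been open even for $m=1$.

\begin{theorem}\label{main}
If $m+1<s\le n$, then
\begin{equation*}
e_{n,m}(s)=m(n-m)+m+1-s .
\end{equation*}
In particular, if $\dim (K)>m+1$ then $P_VK$ has nonempty interior for almost every $V\in G(n,m)$, and $m+1$ cannot be lowered.
\end{theorem}
\noindent So \eqref{PSbound} is sharp exactly when $m=1$. The upper bounds in both theorems extend to Borel sets by passing to compact subsets.

The lower bound in Theorem \ref{main} is an explicit construction, valid for all $n$ and $m$. The upper bound uses the Kakeya estimate in $\bbR^{m+1}$, which is due to C\'ordoba \cite{C} for $m=1$ and to Wang and Zahl \cite{WZ} for $m=2$. For $m\ge3$ we obtain it from the local smoothing theorem announced by OpenAI \cite{OA} (see \cite{XW} for an exposition). A reader who prefers not to rely on that preprint should regard this case as conditional on the Kakeya maximal conjecture. Nothing else below depends on \cite{OA}.

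Some related work should be mentioned. Bourgain \cite{B} and R. Oberlin \cite{RO} combined $L^2$ smoothing with Kakeya estimates to show that certain unions of planes have positive measure, which corresponds to the case $|K|>0$. For singular measures we add a pointwise argument which discards, on each fiber, the places where the fluctuations are large. Counting $(k+1)$-tuples in $k$-planes goes back to Drury \cite{Dr} and Christ \cite{Ch}. Over finite fields, an analog of the threshold $m+1$ was found by Dhar and Dvir \cite{DD}.

There is a companion problem for distances. Mattila and Sj\"olin \cite{MS} proved that the distance set of a compact $E\subset\bbR^d$ has nonempty interior if $\dim (E)>(d+1)/2$. The pinned version asks for a point $x\in E$ such that
\begin{equation*}
\Delta_x(E)=\{|x-y|:y\in E\}
\end{equation*}
has nonempty interior. Such a point exists if $\dim (E)>(d+2)/2$, by \cite{PS}. Borges, Foster, Ou, and Palsson \cite{BFOP} improved this when $d=3$ and obtained the threshold $7/4$ when $d=2$. The only obstruction we have seen is Falconer's example \cite{F} of dimension $d/2$, so one might expect $d/2$ to be critical here as well. That is false in every dimension:

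\begin{theorem}\label{pinned}
For each $d\ge2$ there is a compact $E\subset\bbR^d$ with $\dim (E)\ge(d+1)/2$ such that $\Delta_x(E)$ is nowhere dense for every $x\in E$.
\end{theorem}
\noindent In the plane, $\dim (E)>5/4$ guarantees that some $\Delta_x(E)$ with $x\in E$ has positive length \cite{GIOW}. So the thresholds for positive length and for interior are different. We do not know whether $(d+1)/2$ is the true threshold for the pinned interior problem, and our example says nothing about the unpinned one.

If the pins range over all of $\bbR^d$, we can give an exact answer for large sets. Put
\begin{equation*}
p_d(s)=\sup\,\dim\big(\{x\in\bbR^d:\Delta_x(E)\text{ has empty interior}\}\big),
\end{equation*}
where the supremum is over compact $E\subset\bbR^d$ with $\dim (E)\ge s$. It is shown in \cite{PS} that $p_d(s)\le d+2-s$ for $s>2$; see \cite{IL} for an improvement.

\begin{theorem}\label{pins}
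If $d\ge2$ and $1\le s\le d$, then $p_d(s)\ge d+1-s$. Equality holds if $s>(d+3)/2$.
\end{theorem}
\noindent The new part is the lower bound. The upper bound follows from an $L^2$ estimate of a known type (compare \cite{O}).

\section{Proofs}\label{proofs}

{\it Proof of Theorem \ref{startheorem}:}
A {\it $\delta$-plate} in $\bbR^{m+k}$ is the $\delta$-neighborhood of a $k$-dimensional disc of radius $4$ with center in $B(0,4)$. It has measure comparable to $\delta^m$, and its direction lies in the $km$-dimensional manifold $G(m+k,k)$. For $\gamma\ge0$, let $\cK(m,k,\gamma)$ be the following statement.

\begin{quote}
For each $\epsilon>0$ there is $\eta>0$ such that the following holds for all small $\delta$. If $B\subset\bbR^{m+k}$ is measurable, and $\cT$ is a family of $\delta$-plates with $\delta$-separated directions such that $|T\cap B|\ge\delta^{m+\eta}$ for all $T\in\cT$, then
\begin{equation}\label{K}
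\delta^{km}\,\#\cT\le\delta^{-\gamma-\epsilon}\,|B| .
\end{equation}
\end{quote}

\noindent Theorem \ref{startheorem} follows from the next two lemmas.

\begin{lemma}\label{stars}
The statement $\cK\big(m,k,\frac m{k+1}\big)$ holds for all $m,k\ge1$.
\end{lemma}

\begin{proof}
Put $\lambda=\delta^\eta$ and let $c>0$ be a small constant. Define a {\it star} to be a tuple $(T,y_0,\dots,y_k)$ such that $T\in\cT$, each $y_i$ is in $T\cap B$, and for $i\ge1$ the point $y_i$ is at distance at least $c\lambda$ from the affine span of $y_0,\dots,y_{i-1}$. We measure the set $\Sigma$ of stars by the product of counting measure and Lebesgue measure.

The $c\lambda$-neighborhood of a plane of dimension less than $k$ meets $T$ in a set of measure $\lesssim c\lambda\delta^m$. Choosing the $y_i$ one at a time, we get
\begin{equation}\label{Slower}
|\Sigma|\ge\#\cT\,(\lambda\delta^m/2)^{k+1}.
\end{equation}
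Now fix the leaves $y_0,\dots,y_k$ of a star. The vectors $y_i-y_0$ have bounded length, span a parallelepiped of volume $\gtrsim\lambda^k$, and lie within $2\delta$ of the direction of $T$. So that direction is within $O(\delta\lambda^{-k})$ of their span, and there are $\lesssim\lambda^{-k^2m}$ possibilities for $T$. Hence
\begin{equation}\label{Supper}
|\Sigma|\lesssim\lambda^{-k^2m}|B|^{k+1}.
\end{equation}
Together \eqref{Slower} and \eqref{Supper} give $\delta^{km}\#\cT\lesssim\lambda^{-C}\delta^{-m}|B|^{k+1}$ with $C=C(m,k)$. The left side is $\lesssim1$, so it is bounded by a constant times its $(k+1)$st root. This yields \eqref{K} with $\gamma=m/(k+1)$ if $\eta$ is small enough.
\end{proof}

\begin{lemma}\label{reduction}
Suppose that $\cK(m,k,\gamma)$ holds. If $K\subset\bbR^n$ is compact and $\dim (K)>m+k+\gamma$, then
\begin{equation*}
\dim\big(\cE_m(K)\big)\le m(n-m)+m+k+\gamma-\dim (K).
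\end{equation*}
\end{lemma}

\begin{proof}
Assume that $K\subset B(0,1)$ and fix $\beta$ with $m+k+\gamma<\beta<\dim (K)$. By Frostman's lemma there is a probability measure $\mu$ on $K$ with $\mu(B(x,r))\lesssim r^\beta$. A standard consequence is that, for each polynomial $p$,
\begin{equation}\label{energy}
\int_{|\xi|\le L}|\widehat{p\mu}(\xi)|^2\,d\xi\lesssim L^{n-\beta},\qquad L\ge1 .
\end{equation}
Fix $\epsilon>0$ with $2\epsilon<\beta-m-k-\gamma$, and let $\eta\le\epsilon$ be given by $\cK(m,k,\gamma)$.

Give $O(n)$ a bi-invariant Riemannian metric and Haar probability measure $dR$. For $R\in O(n)$ let $\pi_R x\in\bbR^{m+k}$ consist of the first $m+k$ coordinates of $Rx$, and let $V(R)$ be the span of the first $m$ rows of $R$. We write points of $\bbR^{m+k}$ as $y=(u,v)\in\bbR^m\times\bbR^k$. Then $P_{V(R)}K$ is an isometric copy of
\begin{equation}\label{shadow}
\{u:(u,v)\in\pi_RK\text{ for some }v\}.
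\end{equation}
Choose a radial $\rho\in C_c^\infty(B(0,1))$ on $\bbR^{m+k}$ with $\hat\rho(\zeta)=1+O(|\zeta|^n)$, and put $\rho_t=t^{-m-k}\rho(\cdot/t)$. For $j\ge0$ and $\delta=2^{-j}$ define
\begin{equation*}
g_j^R(y)=\int\rho_{\delta}(y-\pi_Rx)\,d\mu(x),\qquad h_j^R=g_{j+1}^R-g_j^R .
\end{equation*}
Call $R$ {\it $j$-good} if
\begin{equation}\label{good1}
\|h_j^R\|_2\le\delta^{\eta/2}
\end{equation}
and
\begin{equation}\label{good2}
\big|\{v:|h_j^R(u,v)|>\delta^{\eta/2}\}\big|\le\delta^{\eta/2}\quad\text{for every }u\in\bbR^m .
\end{equation}

We first claim that
\begin{equation}\label{claim}
\text{if $R$ is $j$-good for all large $j$, then $V(R)\notin\cE_m(K)$.}
\end{equation}
The functions $g_j^R$ are supported in $B(0,2)$ and have integral one. By \eqref{good1} they converge in $L^2$, and the limit is therefore nonzero. So there is $c>0$ such that $|\{|g_J^R|>c\}|>c$ for all large $J$. Fix such a $J$, so large that $R$ is $j$-good for $j\ge J$ and
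\begin{equation*}
\sum_{j\ge J}2^{-j\eta/2}<4^{-m}c .
\end{equation*}
By Fubini's theorem, some $u$ satisfies
\begin{equation}\label{fiber}
\big|\{v:|g_J^R(u,v)|>c\}\big|>4^{-m}c .
\end{equation}
Since $g_J^R$ is continuous, the set of $u$ satisfying \eqref{fiber} is open. For any such $u$, \eqref{good2} shows that there is a $v$ with $|g_J^R(u,v)|>c$ and $|h_j^R(u,v)|\le2^{-j\eta/2}$ for all $j\ge J$. Then $g_j^R(u,v)\ne0$ for all $j\ge J$. As $g_j^R$ is supported within $2^{-j}$ of the compact set $\pi_RK$, we conclude that $(u,v)\in\pi_RK$. Thus \eqref{shadow} contains a nonempty open set, which proves \eqref{claim}.

To estimate the set of $R$ which are not $j$-good, put
\begin{equation*}
H^R(y)=\sup\{|h_j^{R'}(y')|:\dist(R,R')\le\delta,\ |y-y'|\le\delta\}.
\end{equation*}
We will need the bound
\begin{equation}\label{L2}
\int\|H^R\|_2^2\,dR\lesssim\delta^{\beta-m-k}.
\end{equation}
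By Sobolev embedding on balls of radius $2\delta$ in $O(n)\times\bbR^{m+k}$, it suffices to prove this with $H^R$ replaced by $\delta^\ell$ times a derivative of $h_j^R(y)$ of order $\ell$ in $(R,y)$, for each of finitely many $\ell$. (We differentiate in $R$ along invariant vector fields.) Each such expression is a finite sum, with bounded coefficients, of functions
\begin{equation*}
f^R(y)=\int\psi_\delta(y-\pi_Rx)\,p(x)\,d\mu(x),
\end{equation*}
where $p$ is a monomial and $\psi$ is a derivative of $\rho_{1/2}-\rho$. We have $|\hat\psi(\zeta)|\lesssim\min(|\zeta|^n,|\zeta|^{-n})$. So Plancherel's theorem and polar coordinates give
\begin{equation*}
\int\|f^R\|_2^2\,dR\lesssim\int_{\bbR^n}|\widehat{p\mu}(\xi)|^2\min\big(|\delta\xi|^{2n},|\delta\xi|^{-2n}\big)\,|\xi|^{m+k-n}\,d\xi .
\end{equation*}
Summing \eqref{energy} over dyadic annuli, and using $0<\beta-m-k<2n$, proves \eqref{L2}.

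Let $B^R=\{y:H^R(y)>\delta^{\eta/2}\}$, and call a $\delta$-plate $T$ {\it rich for $R$} if $|T\cap B^R|\ge\delta^{m+\eta}$. Suppose that $j$ is large and that $R$ is within $\delta$ of some $R'$ which is not $j$-good. If \eqref{good1} fails for $R'$, then $\|H^R\|_2>\delta^{\eta/2}$. If \eqref{good2} fails for $R'$, then $B^R$ contains a set $B(u,\delta)\times S$ with $u\in B(0,2)$, $S\subset B(0,2)$, and $|S|>\delta^{\eta/2}$. In that case
\begin{equation}\label{rich}
\text{some plate with direction $\{0\}\times\bbR^k$ is rich for $R$.}
\end{equation}

Regard $O(m+k)$ as a subgroup of $O(n)$. Because $\rho$ is radial, $B^{AR}=A(B^R)$ for $A\in O(m+k)$. So, for fixed $R$, the measure of the set of $A$ for which $AR$ satisfies \eqref{rich} equals the measure of the set of directions of plates rich for $R$. Apply \eqref{K} to a maximal $\delta$-separated set of those directions. With Chebyshev's inequality, this shows that the measure in question is
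\begin{equation*}
\lesssim\delta^{-\gamma-\epsilon}|B^R|\le\delta^{-\gamma-\epsilon-\eta}\|H^R\|_2^2 .
\end{equation*}
Now integrate in $R$ and use \eqref{L2}. We find that the $\delta$-neighborhood of the set of $R$ which are not $j$-good has measure $\lesssim\delta^\kappa$, where
\begin{equation*}
\kappa=\beta-m-k-\gamma-2\epsilon .
\end{equation*}
That set is therefore covered by $\lesssim\delta^{\kappa-D}$ balls of radius $\delta$, where $D=\dim (O(n))$. By \eqref{claim}, it follows that $\{R:V(R)\in\cE_m(K)\}$ has dimension at most $D-\kappa$.

The map $R\mapsto V(R)$ is a smooth fibration with fibers of dimension $D-m(n-m)$. The product inequality for Hausdorff dimension then gives $\dim(\cE_m(K))\le m(n-m)-\kappa$. Let $\epsilon\to0$ and $\beta\to\dim (K)$.
\end{proof}

{\it Proof of Theorem \ref{main}:}
By Lemma \ref{reduction}, the upper bound will follow from $\cK(m,1,0)$. With $N=m+1$, this is a consequence of the following Kakeya estimate. For each $\epsilon>0$ there is $C_\epsilon$ such that, for small $\delta$,
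\begin{equation}\label{kakeya}
\Big|\bigcup_{T\in\cT}Y(T)\Big|\ge\delta^\epsilon\lambda^{C_\epsilon}\,\delta^{N-1}\#\cT
\end{equation}
whenever $\cT$ is a family of $\delta$-tubes in the unit ball of $\bbR^N$ with $\delta$-separated directions and the sets $Y(T)\subset T$ satisfy $|Y(T)|\ge\lambda|T|$. Indeed, we need only rescale and take $Y(T)=T\cap B$ and $\lambda\approx\delta^\eta$, with $\eta$ small compared to $\epsilon/C_\epsilon$.

For $N=2$ the estimate \eqref{kakeya} is in \cite{C}, and for $N=3$ it is contained in \cite[Theorem 1.2]{WZ}. For general $N$, the theorem of \cite{OA} gives
\begin{equation*}
\big\|e^{it\sqrt{-\Delta}}f\big\|_{L^p(\bbR^N\times[1,2])}\lesssim_\epsilon\|f\|_{W^{\epsilon,p}(\bbR^N)},\qquad p=\frac{2N}{N-1},
\end{equation*}
for all $\epsilon>0$. This is known to imply the Kakeya maximal estimate $\|f^*_\delta\|_{L^N(S^{N-1})}\lesssim_\epsilon\delta^{-\epsilon}\|f\|_{L^N}$ (see \cite{T}), which gives \eqref{kakeya} with $C_\epsilon=N$.

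For the lower bound we will impose countably many conditions on a set, each at its own scale, as in \cite{F} and \cite{Mat}. Let $\Omega\subset\bbR^n$ be open and let $0<\alpha\le n$. Call a sequence $(\phi_q)$ of nonnegative continuous functions on $\Omega$ {\it $\alpha$-admissible} if, for each $f\in C_c(\Omega)$ and each $\beta<\alpha$,
\begin{equation}\label{adm}
\int f\phi_q\to\int f\qquad\text{and}\qquad\int_{B(x,r)}|f|\,\phi_q\lesssim r^\beta\quad(r\le1),
\end{equation}
where the implied constant is independent of $q$, $x$, and $r$. Composition with a diffeomorphism preserves admissibility.

\begin{lemma}\label{limit}
Let $Q\subset\Omega$ be a closed ball and suppose that $(\phi_{k,q})_q$ is $\alpha$-admissible for each $k\ge1$. If each $q_k$ is large enough, depending on $q_1,\dots,q_{k-1}$, then
\begin{equation*}
\dim\Big(Q\cap\bigcap_k\supp(\phi_{k,q_k})\Big)\ge\alpha .
\end{equation*}
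\end{lemma}

\begin{proof}
Let $f_0$ be a continuous probability density supported in $Q$, put $f_k=f_{k-1}\phi_{k,q_k}$, and fix positive numbers $\beta_k$ increasing strictly to $\alpha$. If $q_k$ is large enough, then $|\int(f_k-f_{k-1})|\le2^{-k-1}$ and
\begin{equation}\label{step}
\Big|\int_{B(x,r)}(f_k-f_{k-1})\Big|\le2^{-k}r^{\beta_k}\qquad\text{for all $x$ and all $r\le1$.}
\end{equation}
For $r$ below some $r_0$ independent of $q_k$, \eqref{step} follows from the second condition in \eqref{adm} with $\beta=\beta_{k+1}$ and from the boundedness of $f_{k-1}$. For $r_0\le r\le1$ it follows from the first condition, because weak convergence to an absolutely continuous measure is uniform over balls.

Let $\mu$ be a weak limit point of the measures $f_k\,dx$. It has mass at least $1/2$ and is supported on the set in the statement. Summing \eqref{step} shows that $\mu(B(x,r))\lesssim_k r^{\beta_k}$ for every $k$. The mass distribution principle completes the proof.
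\end{proof}

Our admissible sequences come from a pair of anisotropic grids. Such grids are familiar from the Szemer\'edi--Trotter theorem and were used for a non-Euclidean distance problem in \cite{IS}. Fix $n\ge2$, $\theta\in[0,1]$, and $M\ge1$. For $q\ge3$ put
\begin{equation*}
a=\lceil q^\theta\log q\rceil,\qquad b=\lceil q^{1-\theta}\log q\rceil,\qquad\delta=\frac1{100\,nM\,ab}.
\end{equation*}
Let $\chi\ge0$ be continuous, supported in $[-1,1]$, and of integral one. For $p\in\{a,b,ab\}$ set
\begin{equation*}
\chi_p(t)=\frac1{p\delta}\sum_{i\in\bbZ}\chi\Big(\frac{t-i/p}{\delta}\Big).
\end{equation*}
On $\bbR^{n-1}\times\bbR$ define
\begin{equation*}
\Phi_q(u,v)=\chi_{ab}(v)\prod_{i=1}^{n-1}\chi_a(u_i),\qquad
\Phi'_q(u',v')=\chi_{ab}\Big(v'-\frac1{2ab}\Big)\prod_{i=1}^{n-1}\chi_b(u'_i).
\end{equation*}
Suppose that $(u,v)\in\supp(\Phi_q)$, that $(u',v')\in\supp(\Phi'_q)$, and that $|u|,|u'|\le M$. Then $v+v'+u\cdot u'$ lies within $5nM\delta=1/(20ab)$ of $(\bbZ+\frac12)/(ab)$. In particular,
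\begin{equation}\label{miss}
v+v'+u\cdot u'\ne0 .
\end{equation}
Moreover, with $\alpha=1+\theta(n-1)$,
\begin{equation}\label{gridadm}
\text{$(\Phi_q)$ is $\alpha$-admissible and $(\Phi'_q)$ is $(n+1-\alpha)$-admissible.}
\end{equation}
To see this, note that $\Phi_q$ is periodic with mean one and that its periods tend to zero. This gives the first condition in \eqref{adm}. Since $\delta\approx q^{-1}(\log q)^{-2}$, for each $\beta<\alpha$ we have $ra^{1-n}\lesssim r^\beta$ when $\delta\le r\le1$. For those $r$, the bound $\chi_{ab}\lesssim1$ gives
\begin{equation*}
\int_{B(x,r)}\Phi_q\lesssim r\,(r+a^{-1})^{n-1}\lesssim r^\beta .
\end{equation*}
For $r<\delta$ we use instead $\Phi_q\lesssim(a\delta)^{1-n}\lesssim\delta^{\beta-n}$. The argument for $\Phi'_q$ is the same, with $1-\theta$ in place of $\theta$.

By \eqref{miss}, each point of $\supp(\Phi'_q)$ names a hyperplane which locally misses $\supp(\Phi_q)$. But these hyperplanes come in parallel families, so they have too few normals for our purpose. We will separate the normals by a projective transformation.

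Suppose that $m+1<s\le n$, so that $n\ge3$, and choose $\theta$ so that $\alpha=s$. Let $\omega=(1,\omega_*)\in\bbR^{n-1}$, where $\omega_*\in\bbR^{n-2}$ is badly approximable:
\begin{equation}\label{bad}
\dist(j\omega_*,\bbZ^{n-2})\gtrsim|j|^{-1/(n-2)}\qquad\text{for all integers }j\ne0 .
\end{equation}
Take $M=1+|\omega|$. For $y=(\bar y,y_n)\in\bbR^n$ with $|y|<1/(2|\omega|)$, put
\begin{equation*}
\Psi(y)=\frac{y}{1+\bar y\cdot\omega}.
\end{equation*}
This is a diffeomorphism onto its image. If $(u,v)=\Psi(y)$ and $u'=w-v'\omega$ with $w\in\bbR^{n-1}$, then
\begin{equation}\label{projective}
v+v'+u\cdot u'=\frac{y\cdot(w,1)+v'}{1+\bar y\cdot\omega}.
\end{equation}
List the closed subintervals of $[-1,1]$ with distinct rational endpoints as $I_1,I_2,\dots$. Let $\tau_k$ be a continuous probability density supported in $I_k$, and define
\begin{equation*}
\phi_{k,q}(w)=\int\tau_k(v')\,\Phi'_q(w-v'\omega,v')\,dv',\qquad w\in\bbR^{n-1}.
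\end{equation*}
We claim that for each $k$
\begin{equation}\label{normals}
\text{$(\phi_{k,q})_q$ is $(n+1-s)$-admissible on $\bbR^{n-1}$.}
\end{equation}

The first condition in \eqref{adm} follows from \eqref{gridadm} and Fubini's theorem. For the second, fix $w_0$ and, for $\delta\le r\le1$, let $N(r)$ be the number of points of $b^{-1}\bbZ^{n-1}$ within distance $nr$ of the segment $w_0-[-1,1]\omega$. Then
\begin{equation}\label{count}
N(r)\lesssim1+b\,(br)^{n-2}.
\end{equation}
If $br\gtrsim1$, this is a comparison of volumes. If $br$ is small, any two of the points differ by a vector $b^{-1}(j,i)$, with $j\in\bbZ$ and $i\in\bbZ^{n-2}$, such that $|i-j\omega_*|\lesssim br$. This forces $j\ne0$, and so $|j|\gtrsim(br)^{-(n-2)}$ by \eqref{bad}. Since the first coordinates of the points lie in an interval of bounded length, \eqref{count} follows.

Each lattice point carries mass $b^{1-n}$ in the product $\prod_i\chi_b(u'_i)$. For fixed $u'$, the set of $v'$ with $u'+v'\omega\in B(w_0,r)$ has length $\lesssim r$. Thus, for $\delta\le r\le1$ and $\beta<n+1-s$,
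\begin{equation*}
\int_{B(w_0,r)}\phi_{k,q}\lesssim b^{1-n}\,r\,N(r)\lesssim b^{1-n}r+r^{n-1}\lesssim r^\beta ,
\end{equation*}
where we used $n+1-s\le n-1$. Similarly,
\begin{equation*}
\phi_{k,q}(w_0)\lesssim(b\delta)^{1-n}\,\delta\,N(\delta)\lesssim\delta^{\beta-(n-1)},
\end{equation*}
which takes care of $r<\delta$. This proves \eqref{normals}.

Now apply Lemma \ref{limit} twice, with one sequence $(q_k)$ growing fast enough for both applications. The compact sets
\begin{equation*}
K=\Big\{|y|\le\frac1{4|\omega|}\Big\}\cap\bigcap_k\supp(\Phi_{q_k}\circ\Psi),\qquad
W=\{|w|\le1\}\cap\bigcap_k\supp(\phi_{k,q_k})
\end{equation*}
then satisfy $\dim (K)\ge s$ and $\dim (W)\ge n+1-s$. If $w\in W$, then for each $k$ there is $v'\in I_k$ with $(w-v'\omega,v')\in\supp(\Phi'_{q_k})$. By \eqref{miss} and \eqref{projective}, no $y\in K$ has $y\cdot(w,1)=-v'$. So the subset $\{y\cdot(w,1):y\in K\}$ of $[-1,1]$ has empty interior. A nonzero linear functional is an open map, and hence $V\in\cE_m(K)$ whenever $V$ contains $(w,1)$ for some $w\in W$.

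It remains to bound the dimension of this family of $V$'s from below. The map
\begin{equation*}
L\mapsto\operatorname{span}\{(w,1):w\in L\}
\end{equation*}
identifies the affine $(m-1)$-planes $L\subset\bbR^{n-1}$ with an open subset of $G(n,m)$. Those $L$ which meet $W$ and are parallel to a given $U\in G(n-1,m-1)$ are parametrized by $P_{U^\perp}W$. Since $n+1-s<n-m=\dim (U^\perp)$, the Marstrand--Mattila theorem gives $\dim(P_{U^\perp}W)\ge n+1-s$ for almost every $U$. The manifold $G(n-1,m-1)$ has dimension $(m-1)(n-m)$. So the Fubini inequality for Hausdorff measures \cite[Theorem 7.7]{M2} yields
\begin{equation*}
\dim\big(\cE_m(K)\big)\ge(m-1)(n-m)+n+1-s=m(n-m)+m+1-s .
\end{equation*}
(When $m=1$ the planes $L$ are points and this step is immediate.) Theorem \ref{main} is proved.

\medskip

{\it Proof of Theorem \ref{pinned}:}
The radius to be omitted may depend on the pin. We choose the radii so that all the spheres to be avoided pass through one point, and then an inversion turns them into hyperplanes.

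Consider triples $(B,B',z)$, where $B$ and $B'$ are disjoint closed balls with rational centers and radii, and $z\in{\mathbb Q}^d\setminus(B\cup B')$. Fix one such triple. Choose orthonormal coordinates with origin at $z$ in which $B\subset\{x_d>0\}$, and write $x=(\bar x,x_d)$. The maps
\begin{equation*}
\Psi(y)=\frac y{|y|^2},\qquad\Psi'(x)=\Big(\frac{\bar x}{x_d},-\frac1{2x_d}\Big)
\end{equation*}
are diffeomorphisms on neighborhoods of $B'$ and $B$ respectively. If $(u,v)=\Psi(y)$ and $(u',v')=\Psi'(x)$, then
\begin{equation}\label{inversion}
v+v'+u\cdot u'=\frac{2x\cdot y-|y|^2}{2x_d|y|^2}=\frac{|x|^2-|x-y|^2}{2x_d|y|^2}.
\end{equation}
Use the grids above with $n=d$, with $\theta=1/2$, and with $M$ an upper bound for $|\Psi|$ on $B'$ and for $|\Psi'|$ on $B$. Let $\zeta$ and $\zeta'$ be continuous functions with values in $[0,1]$ which equal one on $B$ and $B'$ respectively, and which have disjoint compact supports in the domains of $\Psi'$ and $\Psi$ respectively. By \eqref{gridadm}, the functions
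\begin{equation*}
\phi_q=\zeta\,(\Phi'_q\circ\Psi')+\zeta'\,(\Phi_q\circ\Psi)+1-\zeta-\zeta'
\end{equation*}
form a $\frac{d+1}2$-admissible sequence on $\bbR^d$. We may assume that $\zeta$ and $\zeta'$ equal one on neighborhoods of $B$ and $B'$. Then, in the original coordinates, \eqref{miss} and \eqref{inversion} show that
\begin{equation}\label{omit}
|x-y|\ne|x-z|\quad\text{if $x\in B\cap\supp(\phi_q)$ and $y\in B'\cap\supp(\phi_q)$.}
\end{equation}

There are only countably many triples. So Lemma \ref{limit} gives a compact set $E$ with $\dim (E)\ge(d+1)/2$ which, for every triple, lies in the support of one of the corresponding functions $\phi_q$.

Fix $x\in E$ and a rational closed ball $B'$ not containing $x$. Choose a rational closed ball $B\ni x$ disjoint from $B'$. Let $r\in\Delta_x(E\cap B')$. The sphere of radius $r$ about $x$ is connected and meets $B'$. It is not contained in $B'$, since $B'$ is convex and $x\notin B'$. So it has a point outside $B\cup B'$, and $r$ is a limit of numbers $|x-z|$ with $z\in{\mathbb Q}^d\setminus(B\cup B')$. By \eqref{omit}, none of these numbers lies in $\Delta_x(E\cap B')$. Thus this compact set is nowhere dense.

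The compact set $\Delta_x(E)$ is the union of $\{0\}$ and countably many such sets. By Baire's theorem it is nowhere dense too.

\medskip

{\it Proof of Theorem \ref{pins}:}
For the lower bound, fix disjoint closed balls $B$ and $B'$ and repeat the last construction with $\theta=(s-1)/(d-1)$, letting only $z$ vary. Apply Lemma \ref{limit} to the sequences $\Phi_q\circ\Psi$ on $B'$ and to the sequences $\Phi'_q\circ\Psi'$ on $B$, using the same $(q_k)$. (The proof of the lemma uses these functions only on the ball in question.) By \eqref{gridadm} we obtain compact sets $E\subset B'$ and $F\subset B$ with
\begin{equation*}
\dim (E)\ge s,\qquad\dim (F)\ge d+1-s .
\end{equation*}
As before, $|x-z|\notin\Delta_x(E)$ for all $x\in F$ and all rational $z\notin B\cup B'$. Hence $\Delta_x(E)$ is nowhere dense for every $x\in F$.

Now let $s>(d+3)/2$ and $\dim (E)\ge s$. The set $X$ of pins for which $\Delta_x(E)$ has empty interior is a $G_\delta$. Suppose that $\dim (X)>d+1-s$. Since $d+1-s<(d-1)/2$, we can choose
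\begin{equation*}
\alpha<\min\{\dim (X),(d-1)/2\}\quad\text{and}\quad\beta<s\quad\text{with}\quad\alpha+\beta>d+1 .
\end{equation*}
Let $\nu$ and $\mu$ be Frostman probability measures with exponents $\alpha$ and $\beta$, carried by $X$ and $E$ respectively. Write $\mu=\sum_{j\ge0}\mu_j$ for a Littlewood--Paley decomposition, so that $\|\mu_j\|_2^2\lesssim2^{j(d-\beta)}$ as in \eqref{energy}. Let $\sigma_r$ be normalized surface measure on the sphere of radius $r$ about the origin, and fix a compact interval $I\subset(0,\infty)$.

For $j\ge1$ and a measurable function $r(x)\in I$, define
\begin{equation*}
T_jf(x)=\sigma_{r(x)}\ast\psi_j\ast f(x),
\end{equation*}
where $\hat\psi_j$ is a radial bump function which is supported where $|\xi|\approx2^j$ and equals one on the support of $\hat\mu_j$. The kernel of $T_jT_j^*$ is
\begin{equation*}
c\int\hat\sigma_1(r(x)\xi)\,\hat\sigma_1(r(x')\xi)\,|\hat\psi_j(\xi)|^2e^{i(x-x')\cdot\xi}\,d\xi .
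\end{equation*}
Use polar coordinates and apply the bound $|\hat\sigma_1(\xi)|\lesssim(1+|\xi|)^{-(d-1)/2}$ three times. This shows that the kernel is
\begin{equation*}
\lesssim2^j\big(1+2^j|x-x'|\big)^{-(d-1)/2}.
\end{equation*}
Since $\alpha<(d-1)/2$, its integral against $d\nu(x')$ is $\lesssim2^{j(1-\alpha)}$. By Schur's test,
\begin{equation*}
\int\sup_{r\in I}|\sigma_r\ast\mu_j(x)|^2\,d\nu(x)\lesssim2^{j(1-\alpha)}\|\mu_j\|_2^2\lesssim2^{j(d+1-\alpha-\beta)}.
\end{equation*}

The exponent is negative. So for $\nu$-almost every $x$ the series $\sum_j\sigma_r\ast\mu_j(x)$ converges locally uniformly in $r>0$. Its sum, multiplied by a constant times $r^{d-1}$, is a continuous density on $(0,\infty)$ for the image of $\mu$ under $y\mapsto|x-y|$. This density is not identically zero, because $\mu$ has no atoms, and it vanishes off $\Delta_x(E)$. Therefore $\Delta_x(E)$ contains an interval. This contradicts $\nu(X)=1$ and finishes the proof of Theorem \ref{pins}.

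\end{document}
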